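\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,enumitem}
\usepackage[colorlinks]{hyperref}
\theoremstyle{definition}
\newtheorem{df}{Definition}[section]
\newtheorem{eg}[df]{Example}
\newtheorem{rem}[df]{Remark}
\theoremstyle{plain}
\newtheorem{thm}[df]{Theorem}
\newtheorem{pp}[df]{Proposition}
\newtheorem{lm}[df]{Lemma}
\newcommand{\mc}{\mathcal}
\newcommand{\fk}{\mathfrak}
\newcommand{\scr}{\mathscr}
\newcommand{\ovl}{\overline}
\newcommand{\wtd}{\widetilde}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Rep}{\mathrm{Rep}^{\mathrm f}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Sbb}{\mathbb S}
\newcommand{\Zbb}{\mathbb Z}
\newcommand{\one}{\mathbf 1}
\numberwithin{equation}{section}

\title{Comparison of Two-Dimensional Topological Phases\\ with the Same Anyons}
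\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\setcounter{section}{-1}
\maketitle

\begin{abstract}
Let $\omega_1,\omega_2$ be pure states of quantum spin systems on the plane. Assume that they are completely rational: the cone algebras satisfy Haag duality and the split property, and the anyons form a modular tensor category $\scr C(\omega_i)$ whose dimension is the index of the two-cone inclusion. Chiral states are allowed. It is conjectured that the anyons determine the phase of such a state up to stacking with an invertible phase.

We prove this conjecture for Sopenko's cone-local notion of phase. We obtain three results:
\begin{enumerate}
\item $\omega_1$ is in the phase of $\omega_2\otimes\eta$ for an invertible state $\eta$ if and only if $\scr C(\omega_1)\simeq\scr C(\omega_2)$.
\item $\omega_1$ is in the phase of $\omega_2\otimes\eta$ for some pure state $\eta$ if and only if $\scr C(\omega_2)$ is equivalent to a full braided subcategory of $\scr C(\omega_1)$.
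\item $\omega_1$ is invertible if and only if it has no nontrivial anyons.
\end{enumerate}
The proof compares two $C^*$-Frobenius algebra extensions of one net, by letting the Frobenius algebra alternate along the circle at infinity.
\end{abstract}

\tableofcontents

\section{Introduction}

Two questions about topological phases of spin systems are answered below by a common method:
\begin{itemize}
\item (Completeness) If two states have the same anyons, do they differ by an invertible state?
\item (Factorization) If the anyons of one state occur among those of another, can the first state be split off from the second?
\end{itemize}
We describe the questions first and the method afterwards.

\subsection{Anyons as an invariant of phases}

\subsubsection{The conjecture}

A bosonic gapped phase in two dimensions is expected to be determined by a unitary modular tensor category and a chiral central charge \cite{Kit06,Wen16}. This expectation has two parts. The first says that two phases with the same modular category differ by an \textbf{invertible phase}, that is, by a phase which becomes trivial when stacked with a suitable second phase. The second says that invertible phases are classified by the central charge. Our subject is the first part.

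The category is obtained from a pure state on an infinite lattice by applying superselection theory to the von Neumann algebras of cones \cite{Naa11}. Ogata showed that it is unchanged by quasi-local automorphisms \cite{Oga22}. The conjecture asks for a converse. From an abstract equivalence of categories one must produce an invertible state and a locality-preserving automorphism.

\subsubsection{Earlier work}

The closest result is due to Kim and Ranard \cite{KR24}. They map a state to a string-net state by a constant-depth circuit, assuming exact entanglement bootstrap axioms and a gappable boundary. The boundary assumption excludes chiral phases.

Sopenko \cite{Sop25} introduced a notion of phase in which automorphisms are required to be local with respect to arbitrarily fine covers of the plane by cones. He proved that the complex conjugate of an invertible state is an inverse of it. For conformal nets, invertibility of nets of $\mu$-index one is announced in \cite{DH11}. Jones, Sopenko and Thorngren \cite{JST26} prove that the discretization of a holomorphic conformal net is invertible. The cone algebras of a lattice state carry no conformal symmetry, so these two results do not apply to them.

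\subsubsection{Results}

We use Sopenko's notion of phase, written $\sim$ (Def. \ref{phase}). A state $\omega$ is \textbf{completely rational} if its cone algebras satisfy Haag duality and the split property, and if it has a modular category $\scr C(\omega)$ of sectors whose dimension equals the two-cone index (Def. \ref{rational}). For conformal nets these are the properties established by Kawahigashi, Longo and M\"uger \cite{KLM01}. Their lattice versions were studied for the toric code and abelian quantum doubles in \cite{Naa13,FN15}. The category of every completely rational conformal net, chiral or not, occurs for a completely rational state of qubits on $\Zbb^2$ (Exp. \ref{example}).

\begin{thm}[$\subset$ Thm. \ref{main}]
Let $\omega_1,\omega_2$ be completely rational states.
\begin{enumerate}[label=(\arabic*)]
\item $\omega_1\sim\omega_2\otimes\eta$ for some invertible $\eta$ if and only if $\scr C(\omega_1)\simeq\scr C(\omega_2)$ as braided $C^*$-tensor categories.
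\item $\omega_1\sim\omega_2\otimes\eta$ for some pure $\eta$ if and only if there is a fully faithful braided $*$-functor $\scr C(\omega_2)\to\scr C(\omega_1)$.
\item $\omega_1$ is invertible if and only if $\scr C(\omega_1)$ is trivial.
\end{enumerate}
\end{thm}

Thus the group of invertible phases acts transitively on the completely rational phases with given anyons. Part (2) lifts M\"uger's factorization of modular categories \cite{Mug03} to phases. No translation invariance, boundary condition or vanishing of the correlation length is assumed.

\begin{rem}
The relation $\sim$ is implied by equivalence under quasi-local Hamiltonian evolution, and it may be coarser. So our theorem does not contain that of \cite{KR24}, which reaches a finer conclusion for non-chiral states. We do not construct a Hamiltonian for $\eta$, we do not prove that its phase is unique, and we do not classify invertible phases.
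\end{rem}

\subsection{From extensions of nets to equivalences of phases}

\subsubsection{Extensions as subtheories}

Our starting point is the method by which Gui compares extensions of vertex operator algebras and of conformal nets \cite{Gui25}. All charged fields of a theory form a universal extension, the categorical extension \cite{Gui21}. An ordinary extension is a subtheory of it, whose fields are universal charged operators followed by the multiplication of a $C^*$-Frobenius algebra \cite[Sec. 3.2]{Gui25}. Locality is inherited from the universal theory. Two constructions are then identified by proving an inclusion and applying Haag duality \cite[Sec. 6.3]{Gui25}.

We apply this method to cone algebras, with one change: \emph{the Frobenius algebra is allowed to depend on the direction}. Given a net $\mc M$ and two commutative Frobenius algebras $P,Q$, we place fields of $P$ and of $Q$ alternately around the circle. We show that such a system of fields can be realized inside the extension $\mc M_P$, and also inside $\mc M_Q$. If $P$ and $Q$ are transversal (Def. \ref{transversal}), it locally generates the extension in both cases. Writing $\approx$ for the relation on nets that corresponds to $\sim$, we get:

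\begin{thm}[$=$ Thm. \ref{comparison}]
If $P$ and $Q$ are transversal, then $\mc M_P\approx\mc M_Q$.
\end{thm}

A single boundary between two extensions is studied in \cite{BKLR16}. The projection used in our generation lemma is a form of the projection onto local modules in \cite{KO02}.

\subsubsection{Three layers}

Let $\mc M,\mc N$ be the nets of two states with the same anyons. The net $\mc M\otimes\ovl{\mc N}\otimes\mc N$ has two Longo--Rehren extensions \cite{LR95}, one involving the first two layers and one involving the last two. Modularity says that they are transversal. Hence $\mc E\otimes\mc N\approx\mc M\otimes\mc B$ for two nets $\mc E,\mc B$ of index one. To remove $\mc B$ we prove:

\begin{thm}[$=$ Thm. \ref{invertible}]
If $\mc B$ is a split Haag dual net of index one, then $\mc B\otimes\ovl{\mc B}$ is equivalent to the trivial net.
\end{thm}

The proof uses permutations of three copies of the net in place of conformal symmetry. The connection between flips and the split property goes back to \cite{DL83}.

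\subsection{Structure of the article}

Section 1 translates phases into the language of nets and realizes every net on a lattice. Section 2 constructs extensions. Sections 3 and 4 prove Thm. \ref{comparison} and Thm. \ref{invertible}. Section 5 proves the main theorem and gives examples.

\section{Phases and nets}

\subsection{Preliminaries}

All Hilbert spaces are separable. A factor is \textbf{admissible} if it is injective and infinite. The index $[Y:X]$ of an inclusion of factors is the minimal index. It is multiplicative in towers and under tensor products. We use four standard facts.
\begin{enumerate}[label=(F\arabic*)]
\item Two normal representations of a factor with infinite commutants are unitarily equivalent.
\item An admissible factor $X$ is generated by an increasing sequence of unital subalgebras $M_{2^n}(\mathbb C)$ \cite{Con76,EW76}, and $X\simeq X\otimes B(\ell^2)$. So $X$ contains a weakly dense unital copy of the universal UHF algebra $\fk Q$. A factor generated by finitely many commuting admissible factors is admissible.
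\item Commuting factors $X,Y$ on $\mc H$ are called \textbf{split} if $x\otimes y\mapsto xy$ extends to an isomorphism $X\otimes Y\simeq X\vee Y$. If moreover $(X\vee Y)'$ is infinite, then (F1) gives $\mc H=\mc H_-\otimes\mc H_+$, where $X$ acts on $\mc H_-$ and $Y$ on $\mc H_+$, each with infinite commutant.
\item Two weakly dense unital copies $\fk A,\fk B$ of $\fk Q$ in an admissible factor $X$ are conjugate by a unitary of $X$ \cite[Sec. 3]{Pow67}.
\end{enumerate}
We recall the proof of (F4). Let $F\subset\fk A\cap\fk B$ and $F\subset G\subset\fk A$ be unital matrix algebras. Some unitary $v\in F'\cap X$ conjugates $G$ into $\fk B$. After multiplying $v$ by a unitary of $F'\cap\fk B$, it is as close to $1$ as we wish in the $*$-strong topology. Now alternate the roles of $\fk A$ and $\fk B$, exhaust both in norm, and take the product of the unitaries.

Let $\Sbb=\mathbb R/\Zbb$. An \textbf{arc} is a nonempty proper subset $[a,b)\subset\Sbb$ with dyadic endpoints. Its complement $I'$ is again an arc. A \textbf{partition} is a finite partition of $\Sbb$ into arcs, called cells. Its \textbf{mesh} is the largest length of a cell.

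A \textbf{spin system} is a locally finite family of sites in $\mathbb R^2$, each carrying a finite-dimensional Hilbert space. Let $\fk A$ be its quasi-local $C^*$-algebra. A site $x$ has direction $\arg(x)/2\pi\in\Sbb$, and the origin is given direction $0$. The sites with direction in $I$ generate $\fk A_I$. A \textbf{layer} is an automorphism $\bigotimes_W\alpha_W$, where $W$ runs through a partition and $\alpha_W$ is an automorphism of $\fk A_W$. We call the $\alpha_W$ gates. A \textbf{trivial extension} of a state is its stack with a pure product state.

\begin{df}\label{phase}
For pure states we write $\omega_1\sim\omega_2$ if, for every $\eps>0$, there are trivial extensions $\wtd\omega_1,\wtd\omega_2$ on one spin system such that
\[
\wtd\omega_1=\wtd\omega_2\circ\alpha\circ\beta\circ\Ad u,
\]
where $\alpha,\beta$ are layers of mesh at most $\eps$ and $u\in\fk A$ is unitary. A pure state $\eta$ is \textbf{invertible} if $\eta\otimes\eta_1$ is equivalent to a product state for some pure $\eta_1$.
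\end{df}

\begin{rem}\label{regroup}
Let $\alpha=\alpha_1\cdots\alpha_d$ be a product of layers of mesh at most $\eps$, and let $\Sigma\subset\Sbb$. Going from left to right, mark a gate if its cell meets $\Sigma$ or the cell of a marked gate in an earlier layer. Marked gates commute with later unmarked gates. So $\alpha=\beta\gamma$, where the gates of $\beta$ avoid $\Sigma$ and those of $\gamma$ lie within $d\eps$ of $\Sigma$.

Taking for $\Sigma$ a finite dyadic set with spacing about $4d\eps$, we see that $\alpha$ is a product of two layers of mesh $O(d\eps)$. Taking for $\Sigma$ the complement of the bases of every second cone in a conical cover, we see that Def. \ref{phase} agrees with the definition in \cite[Sec. 2]{Sop25}. (As explained there, moving the apex only contributes an inner automorphism.)
\end{rem}

\subsection{Phases in terms of nets}

\begin{df}
A \textbf{net} $\mc M$ on $\mc H$ assigns to each arc an admissible factor $\mc M(I)$ such that:
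\begin{enumerate}[label=(\alph*)]
\item (Locality) Algebras of disjoint arcs commute.
\item (Additivity) $\mc M(I\cup J)=\mc M(I)\vee\mc M(J)$ if $I,J$ are disjoint and $I\cup J$ is an arc.
\item (Irreducibility) $\mc M(I)\vee\mc M(I')=B(\mc H)$.
\end{enumerate}
The net is \textbf{Haag dual} if $\mc M(I)'=\mc M(I')$ for all $I$. It is \textbf{split} if algebras of arcs with disjoint closures are split. A split net has \textbf{index} $\mu$ if
\[
\big[(\mc M(I_2)\vee\mc M(I_4))':\mc M(I_1)\vee\mc M(I_3)\big]=\mu
\]
for every partition into four consecutive arcs $I_1,\dots,I_4$.
\end{df}

Tensor products $\mc M\otimes\mc N$ and complex conjugates $\ovl{\mc M}$ are formed arc by arc.

Fix a spin system with $\fk A_I\simeq\fk Q$ for all $I$, together with a pure product state. Given a pure state $\omega$, stack it with this fixed state, let $\pi$ be the GNS representation, and set $\mc M_\omega(I)=\pi(\fk A_I)''$. This is a net. The net of the fixed state is denoted by $\one$. Its algebras are of type $\mathrm I_\infty$.

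A \textbf{configuration} is a family of commuting admissible factors, indexed by the cells of a partition and generating all bounded operators. A net gives a configuration on each partition. Merging consecutive cells and taking generated algebras gives a \textbf{coarsening}. Two configurations are \textbf{$\eps$-adjacent} if they have unitarily equivalent coarsenings on one partition of mesh at most $\eps$.

\begin{df}
We write $\mc M\approx\mc N$ if there is $d$ such that, for every $\eps>0$, a chain of at most $d$ $\eps$-adjacencies joins a configuration of $\mc M$ to one of $\mc N$.
\end{df}

Two configurations of the same net of mesh at most $\eps$ are both $\eps$-adjacent to a common refinement. So $\approx$ is an equivalence relation. It is compatible with tensor products.

A configuration is unchanged, up to unitary equivalence, when each of its factors is tensored with a type I factor. Indeed, by (F2) each factor already has $B(\ell^2)$ as a tensor factor, and these copies of $B(\ell^2)$ commute. In particular $\mc M\otimes\one\approx\mc M$ and $\mc M_{\omega\otimes\eta}\approx\mc M_\omega\otimes\mc M_\eta$.

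\begin{pp}\label{dictionary}
We have $\omega_1\sim\omega_2$ if and only if $\mc M_{\omega_1}\approx\mc M_{\omega_2}$.
\end{pp}

\begin{proof}
Trivial extensions and inner automorphisms do not change configurations, and a layer does not change the configuration on its own partition. This proves ``only if''.

For the converse, extend both states to one spin system with $\fk A_I\simeq\fk Q$ for all $I$. By (F2), every configuration has the form $(\pi(\fk A_W)'')_W$ for an irreducible representation $\pi$ of $\fk A$. Suppose that $\pi,\wtd\pi$ give $\eps$-adjacent configurations. After a unitary identification we have $\pi(\fk A_V)''=\wtd\pi(\fk A_V)''$ for all cells $V$ of a partition of mesh at most $\eps$. By (F4),
\[
\wtd\pi|_{\fk A_V}=\Ad u_V\circ\pi\circ\alpha_V
\]
for a unitary $u_V\in\pi(\fk A_V)''$ and an automorphism $\alpha_V$ of $\fk A_V$. So $\prod_Vu_V$ implements an equivalence $\wtd\pi\simeq\pi\circ\bigotimes_V\alpha_V$. Therefore the two GNS representations differ by $d$ layers. Rem. \ref{regroup} reduces these to two layers, and Kadison's transitivity theorem provides the unitary $u\in\fk A$.
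\end{proof}

\subsection{The lattice state associated to a net}

Let $\scr D_k$ be the partition into the arcs $[j2^{-k},(j+1)2^{-k})$. An arc has \textbf{level} $k$ if it is a union of cells of $\scr D_k$.

\begin{pp}\label{realize}
Let $\mc E$ be a net on $\mc H$, and let $\fk A$ be the algebra of qubits on $\Zbb^2$. There are an irreducible representation $\pi$ of $\fk A$ on $\mc H$ and unitaries $U_3=1,U_4,\dots$ such that
\[
\pi(\fk A_I)''=U_k\mc E(I)U_k^*\qquad\text{for all arcs $I$ of level $k$},
\]
and $U_{k+1}=U_k\prod_{W\in\scr D_k}e_W$ with unitaries $e_W\in\mc E(W)$. In particular, $\mc E\approx\mc M_\eta$ for every vector state $\eta$ of $\pi$.
\end{pp}

\begin{proof}
We construct $U_k$ and radii $r_k\to\infty$, starting from $r_3=0$. At stage $k$, the map $\pi$ is defined on the sites with $|x|<r_k$. Those with direction in $W\in\scr D_k$ are sent into $X_W=U_k\mc E(W)U_k^*$.

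Let $W_0,W_1$ be the halves of $W$. The sites already placed in $X_W$ generate a matrix algebra $F_0\otimes F_1$, where $F_i$ comes from the directions in $W_i$. The factor $U_k\mc E(W_i)U_k^*$ contains a unital copy of $F_i$, and any two unital embeddings of a matrix algebra in $X_W$ are unitarily conjugate. So there is a unitary $e_W\in\mc E(W)$ with
\[
F_i\subset U_ke_W\mc E(W_i)e_W^*U_k^*\qquad(i=0,1).
\]
This defines $U_{k+1}$. The algebras of arcs of level $k$ are unchanged.

For $V\in\scr D_{k+1}$, the relative commutant in $X_V$ of the sites already placed is admissible. So it is generated by an increasing sequence of algebras $M_{2^n}(\mathbb C)$. Fix $n$, and choose $r_{k+1}>r_k+1$ so that every $V$ receives at least $n$ new sites. Map these sites into the relative commutant so that their image contains the $n$-th algebra.

For each cell $W$, fix a strongly dense sequence in the unit ball of $X_W$ at the stage when $X_W$ is defined. Fix also a metric for the strong topology on the unit ball of $B(\mc H)$. By Kaplansky's density theorem we can take $n$ so large that, for all $W\in\scr D_3\cup\dots\cup\scr D_k$, the first $k$ terms of the sequence are within $1/k$ of the image of the unit ball of $\fk A_W$. In the limit, $\pi(\fk A_W)''=X_W$ for all cells $W$.
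\end{proof}

\section{$C^*$-Frobenius algebras and extensions of nets}

Throughout this section, $\mc M$ is a Haag dual net on $\mc H$.

\subsection{Preliminaries}

An arc is \textbf{inner} if its closure does not contain $0$. Disjoint inner arcs are ordered from left to right. A \textbf{sector} $\rho$ is a family of normal representations $\rho_I$ of the $\mc M(I)$ on $\mc H$, compatible with inclusions, such that $\rho_{J'}=\id$ for some inner arc $J$. We then say that $\rho$ is \textbf{localized} in $J$. By (F1), $\rho$ is equivalent to a sector localized in any prescribed inner arc. If $\rho,\sigma$ are localized inside an arc $K$, then Haag duality and additivity give
\[
\rho_K(\mc M(K))\subset\mc M(K),\qquad\Hom(\rho,\sigma)=\Hom(\rho_K,\sigma_K)\subset\mc M(K).
\]

The usual construction \cite{FRS89,Naa11} makes the sectors into a braided $C^*$-tensor category, with composition as tensor product. We have $(\rho\sigma)_K=\rho_K\sigma_K$ if $K$ contains the localization arc of $\sigma$ or is disjoint from it. Sectors localized in disjoint arcs commute. If $u\in\Hom(\rho_1,\rho)$ is unitary, the braiding satisfies
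\begin{equation}\label{braid}
\sigma(u)u^*=\begin{cases}\mathbb B_{\rho,\sigma}&\text{if $\rho_1$ is localized to the right of $\sigma$},\\ \mathbb B_{\sigma,\rho}^*&\text{if $\rho_1$ is localized to the left of $\sigma$}.\end{cases}
\end{equation}
Let $\Rep(\mc M)$ be the subcategory of dualizable sectors. For these we have $[\mc M(K):\rho(\mc M(K))]=d(\rho)^2$ \cite{LRo97}. We put
\[
S(\rho,\sigma)=\mathrm{Tr}(\mathbb B_{\sigma,\rho}\mathbb B_{\rho,\sigma}).
\]

\begin{df}\label{rational}
A net $\mc M$ is \textbf{completely rational} if it is Haag dual and split, and if $\Rep(\mc M)$ has a full replete modular fusion subcategory $\scr C(\mc M)$ such that $\mc M$ has index $\dim\scr C(\mc M)=\sum_xd(x)^2$. Here $x$ runs through the classes of simple objects. A pure state $\omega$ is completely rational if $\mc M_\omega$ is, and we write $\scr C(\omega)=\scr C(\mc M_\omega)$.
\end{df}

Step 2 of the proof of Prop. \ref{invariance} shows that $\scr C(\mc M)$ is then all of $\Rep(\mc M)$.

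\subsection{Fields}

Let $X$ be an infinite factor. A \textbf{$C^*$-Frobenius algebra} on $X$ is a triple $P=(\theta,w,m)$, where $\theta$ is a dualizable endomorphism, $w\in\Hom(\id,\theta)$ is an isometry, $m\in\Hom(\theta^2,\theta)$, and
\[
mw=m\theta(w)=1,\qquad m^2=m\theta(m),\qquad m^*m=m\theta(m^*),\qquad mm^*=d(\theta).
\]
Then $r=m^*w$ is a standard solution of the conjugate equations for $\theta$. We call $P$ \textbf{haploid} if $\Hom(\id,\theta)=\mathbb Cw$.

\begin{df}
Let $\pi$ be a normal representation of $X$. A \textbf{$P$-field for $\pi$} is a bounded operator $\psi$ such that, for all $a\in X$,
\begin{equation}\label{field}
\pi(a)\psi=\psi\pi(\theta(a)),\qquad\psi^2=\psi\pi(m),\qquad\psi\pi(w)=1,\qquad\psi^*=\psi\pi(r).
\end{equation}
\end{df}

For example, $m$ is a $P$-field for $\theta$. From \eqref{field} we obtain
\begin{equation}\label{psistar}
\psi^*\psi=\psi\pi(m^*),\qquad\psi\psi^*=d(\theta).
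\end{equation}
We need the following facts; see \cite{Lon94} and \cite[Ch. 3, 4]{BKLR15}.
\begin{enumerate}[label=(E\arabic*)]
\item There are a von Neumann algebra $X_P\supset X$ and a $P$-field $\psi\in X_P$ such that each element of $X_P$ is uniquely of the form $\psi a$ with $a\in X$. For any $P$-field $\varphi$ for $\pi$, the map $\psi a\mapsto\varphi\pi(a)$ is a normal representation of $X_P$.
\item $\mathbb E(\psi a)=w^*a$ is a faithful normal conditional expectation onto $X$ of finite index. In particular, $X_P$ is injective if $X$ is.
\item $X_P$ is a finite direct sum of factors, and the indices of $X$ in the summands add up to $d(\theta)$. If $P$ is haploid, then $X_P$ is a factor.
\end{enumerate}

Now let $P$ be a $C^*$-Frobenius algebra in $\Rep(\mc M)$, localized in $J$. It is \textbf{commutative} if $m\mathbb B_{\theta,\theta}=m$. It restricts to a $C^*$-Frobenius algebra on $\mc M(K)$ for each $K\supset J$. By \eqref{field}, a $P$-field commutes with $\pi(\mc M(I))$ for all arcs $I\subset K$ disjoint from $J$.

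\begin{lm}\label{fields}
Let $K\supset J$ be inner, let $\psi$ be a $P$-field for a representation $\pi$ of $\mc M(K)$, and let $J_1\subset K$ be an arc.
\begin{enumerate}[label=(\alph*)]
\item Let $u\in\Hom(\theta_1,\theta)$ be unitary, with $\theta_1$ localized in $J_1$. Then the \textbf{transport} $\psi_1=\psi\pi(u)$ is a field for the copy $(\theta_1,u^*w,u^*m\theta(u)u)$ of $P$.
\item If $P$ is commutative and $J\cap J_1=\emptyset$, then $\psi_1$ commutes with $\psi$ and $\psi^*$.
\item Let $Q=(\sigma,v,q)$ be localized in $J_1$, where $J\cap J_1=\emptyset$. Then $PQ=(\theta\sigma,wv,mq)$ is a $C^*$-Frobenius algebra. If $\chi$ is a $Q$-field for $\pi$ commuting with $\psi$, then $\psi\chi$ is a $PQ$-field, and $\psi=\psi\chi\pi(v)$, $\chi=\psi\chi\pi(w)$.
\end{enumerate}
\end{lm}

\begin{proof}
Part (a) follows by substitution in \eqref{field}. So does (c), since $\theta$ fixes $v,q$ and $\sigma$ fixes $w,m$. For (b), we have $\psi\psi_1=\psi\pi(mu)$ and $\psi_1\psi=\psi\pi(m\theta(u))$. These agree by \eqref{braid} and commutativity. Since $r\in\mc M(J)$, the field $\psi_1$ also commutes with $\psi^*=\psi\pi(r)$.
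\end{proof}

\subsection{The net $\mc M_P$ associated to $P$}

Let $P=(\theta,w,m)$ be haploid and commutative. For each inner arc $J$ choose a unitary $u_J\in\Hom(\theta_J,\theta)$ with $\theta_J$ localized in $J$. Let $P_J$ be the resulting copy of $P$, and set
\begin{equation}\label{extension}
\psi_J=m\,\theta(u_J),\qquad\mc M_P(K)=\psi_J\,\theta_K(\mc M(K))\quad(J\subset K\text{ inner}).
\end{equation}
This is the formula $\mu L(\xi,\wtd I)$ of \cite[Sec. 3.2]{Gui25} written with endomorphisms: $\theta(u_Ja)$ is the charged operator and $m$ is the multiplication.

\begin{pp}\label{ext}
$\mc M_P(K)$ does not depend on $J$, and $\mc M_P$ is a Haag dual net. If $\mc M$ is split and has finite index $\mu$, then $\mc M_P$ is split and has index $\mu/d(\theta)^2$.
\end{pp}

\begin{proof}
Write $\mc E=\mc M_P$ and $d=d(\theta)$. As $\psi_J\in\Hom(\theta\theta_J,\theta)$, it is a $P_J$-field for $\theta_K$ if $K\supset J$, and it commutes with $\theta_K(\mc M(K))$ if $K\cap J=\emptyset$. By (E1)--(E3), $\mc E(K)$ is an admissible factor containing $\theta(\mc M(K))$ with index $d$. For any choice of inner arcs in $K$ and $K'$, Lem. \ref{fields}(b) gives
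\[
\theta(\mc M(K))\subset\mc E(K)\subset\mc E(K')'\subset\theta(\mc M(K'))'.
\]
The total index is $d^2$, as one sees by localizing $\theta$ in $K$. The first and last inclusions have index $d$. Hence $\mc E(K)=\mc E(K')'$. This proves Haag duality and the independence of $J$. The remaining axioms follow from \eqref{extension}.

Assume that $\mc M$ is split, and let $I,K$ have disjoint closures. Choose a type I factor $F$ with $\mc M(I)\subset F\subset\mc M(K')$. Then $\theta(F)\subset\mc E(K)'$, so $\theta(\mc M(I))$ and $\mc E(K)$ are split. For inner $J\subset I$, the operator $\psi_J$ is a $(P_J\otimes\id)$-field for the resulting normal representation of $\mc M(I)\otimes\mc E(K)$. By (E1), $\mc E(I)$ and $\mc E(K)$ are split.

Finally take consecutive arcs $I_1,\dots,I_4$, and abbreviate $\mc M(I_1)\vee\mc M(I_3)$ to $\mc M_{13}$, and so on. We may localize $\theta$ in $I_1$. In the tower
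\[
\theta(\mc M_{13})\subset\mc E_{13}\subset\mc E_{24}'\subset\mc M_{24}',
\]
the total index is $d^2\mu$, and the first and last inclusions have index $d^2$. So the middle one has index $\mu/d^2$.
\end{proof}

\section{Comparison of two extensions}

\subsection{The setting}

Let $\mc M$ be a Haag dual net. Let $P=(\theta,w,m)$ and $Q=(\sigma,v,q)$ be haploid commutative $C^*$-Frobenius algebras in $\Rep(\mc M)$.

\begin{df}\label{transversal}
$P$ and $Q$ are \textbf{transversal} if $S(\theta,s)=0$ for every nontrivial simple summand $s$ of $\sigma$, and $S(t,\sigma)=0$ for every nontrivial simple summand $t$ of $\theta$.
\end{df}

We assume transversality throughout this section. It implies $d(\theta)=S(\theta,\sigma)=d(\sigma)$. We denote this number by $d$.

On inner arcs we identify $\mc M(K)$ with its image in $\mc M_P(K)$. Then each $\psi_J$ is a field for the inclusion map.

\subsection{Inserting $Q$ into $\mc M_P$}

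\begin{lm}\label{generation}
Let $I$ be an inner arc containing disjoint arcs $A,B,C$, listed from left to right. Assume that $Q$ is localized in $B$. Then $\mc M_P(I)$ is generated by $\sigma(\mc M(I))$, $\psi_A$, $q$ and $\psi_C$.
\end{lm}

\begin{proof}
Let $Y\subset\mc M_P(I)$ be the von Neumann algebra that they generate. In this proof we write $(\theta,w,m)$ for $P_A$ and $\psi$ for $\psi_A$. We have $\psi_C=\psi u$ for a unitary $u\in\Hom(\theta_C,\theta)\subset\mc M(I)$.

Since $B$ is disjoint from $A$ and $C$, the operators $\psi$ and $\psi_C$ are also fields for the representation $\sigma$. Transport $\psi_C$ back to $A$ in this representation. The result is a second $P_A$-field for $\sigma$,
\[
\varphi=\psi_C\,\sigma(u^*)=\psi z,\qquad z=u\sigma(u^*).
\]
By \eqref{braid} we have $\mathbb B_{\sigma,\theta}=1$ and $z=(\mathbb B_{\sigma,\theta}\mathbb B_{\theta,\sigma})^*$. Set $y=\varphi\psi^*\in Y$.

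Step 1. We show that $y\geq0$. Since $\psi$ commutes with $\psi_C=\varphi\sigma(u)$, we have
\[
\psi\varphi=\varphi\psi\,\sigma(\theta(u)u^*).
\]
Commutativity of $P$ gives $\theta(u)u^*m^*=m^*$. Hence $\psi\varphi\sigma(m^*)=\varphi\psi\sigma(m^*)$. Call this operator $t$. By \eqref{field},
\[
y=\varphi\psi^*=t\sigma(w)=\psi\varphi^*=y^*.
\]
By \eqref{psistar}, $y\psi=\varphi\psi^*\psi=t$ and $y\varphi=\psi\varphi^*\varphi=t$. Therefore
\[
y^2=y\varphi\psi^*=y\psi\psi^*=d\,y.
\]
So $y/d$ is a projection.

Step 2. We show that $y=d\,vv^*$. By \eqref{field}, $y=\psi z\psi r=\psi m\theta(z)r$. Thus
\[
\mathbb E(y)=r^*\theta(z)r,
\]
which is the partial trace of $z$ over $\theta$. On a simple summand $s$ of $\sigma$ it acts as the scalar $\ovl{S(\theta,s)}/d(s)$. By transversality, $\mathbb E(y)=d\,e$, where $e=vv^*$. As $y\geq0$ and $\mathbb E$ is faithful, $y(1-e)=0$. On the other hand, $v\in\mc M(B)$ commutes with $\psi$, $\psi^*$ and $u$, and $\sigma(u^*)v=vu^*$. So $zv=v$ and $yv=\psi v\psi^*=d\,v$. This proves $y=d\,e$.

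Step 3. We now know that $e\in Y$. Since $qv=1$, we get $v=eq^*\in Y$. For $a\in\mc M(I)$ it follows that $a=qva=q\sigma(a)v\in Y$. So $Y$ contains $\psi\mc M(I)=\mc M_P(I)$.
\end{proof}

\subsection{The comparison theorem}

\begin{thm}\label{comparison}
If $P$ and $Q$ are transversal, then $\mc M_P\approx\mc M_Q$.
\end{thm}

\begin{proof}
Let $n\geq16$ be a power of $2$. Put $t_i=i/n$ and $W_i=[t_i,t_{i+1})$. Let $J_i^-$ be the right half of $W_{i-1}$ and $J_i^+$ the left half of $W_i$. Assign $P$ to the points $t_i$ with $i$ even and $Q$ to those with $i$ odd. For $1\leq i\leq n-1$, fix copies of the assigned algebra localized in $J_i^-$ and $J_i^+$. Fix also the unitary $u_i\in\mc M(J_i^-\cup J_i^+)$ that transports fields from the first copy to the second.

Step 1. We construct a configuration from $\mc M_P$. Let $K=[t_2,t_{n-2})$. For odd $i$, let $(\sigma_i,v_i,q_i)$ be the copy of $Q$ in $J_i^-$. Define
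\[
\pi=\sigma_3\sigma_5\cdots\sigma_{n-3}:\mc M(K)\to\mc M(K)\subset\mc M_P(K).
\]
Whenever $J_i^\pm\subset K$, define
\[
\varphi_i^\pm=\psi_{J_i^\pm}\quad(i\text{ even}),\qquad\varphi_i^-=q_i,\quad\varphi_i^+=q_i\pi(u_i)\quad(i\text{ odd}).
\]
Because sectors localized in disjoint arcs commute, $\varphi_i^\pm$ is a field for $\pi$, belonging to the algebra in $J_i^\pm$. For both parities we have
\begin{equation}\label{link}
\varphi_i^+=\varphi_i^-\pi(u_i)\qquad(3\leq i\leq n-3).
\end{equation}
Any two of these fields commute with each other and with each other's adjoints. For equal $i$ this is Lem. \ref{fields}(b). For different $i$ it holds because $\varphi_i^\pm\in\mc M_P(J_i^-\cup J_i^+)$.

For $2\leq i\leq n-3$, let $Z_i$ be generated by $\pi(\mc M(W_i))$, $\varphi_i^+$ and $\varphi_{i+1}^-$. These von Neumann algebras commute with one another. They are injective by Lem. \ref{fields}(c), (E1) and (E2). Lem. \ref{generation}, applied with $(A,B,C)=(J_{i-1}^+,J_i^-,J_{i+1}^-)$, gives
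\begin{equation}\label{pairs}
Z_{i-1}\vee Z_i=\mc M_P(W_{i-1}\cup W_i)\qquad(i=3,5,\dots,n-3).
\end{equation}
So each $Z_i$ is a factor. It is infinite because it contains $\pi(\mc M(W_i))$. Together with $\mc M_P(K')$, the $Z_i$ form a configuration $\scr Z$. By \eqref{pairs}, it is $4/n$-adjacent to a configuration of $\mc M_P$.

Step 2. Repeat the construction in $\mc M_Q$ on the arc $\wtd K=[t_1,t_{n-1})$, inserting $P$ at $t_2,t_4,\dots,t_{n-2}$. This gives a representation $\wtd\pi$, fields $\wtd\varphi_i^\pm$ for the same Frobenius algebras, and factors $\wtd Z_i$ for $1\leq i\leq n-2$. They satisfy \eqref{link} and
\begin{equation}\label{pairs2}
\wtd Z_{i-1}\vee\wtd Z_i=\mc M_Q(W_{i-1}\cup W_i)\qquad(i=2,4,\dots,n-2).
\end{equation}
Together with $\mc M_Q(\wtd K')$, they form a configuration $\wtd{\scr Z}$, which is $2/n$-adjacent to a configuration of $\mc M_Q$.

Step 3. We identify the two constructions on $K$. By Lem. \ref{fields}(c),
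\[
\varphi_2^+\,\varphi_3^-\,\varphi_4^-\cdots\varphi_{n-2}^-
\]
is a field for a product $\Theta$ of $n-3$ Frobenius algebras, which has dimension $d^{n-3}$. By (E1), it defines a normal representation of $\mc M(K)_\Theta$. By Lem. \ref{fields}(c), \eqref{link} and \eqref{pairs}, the image is $Z_2\vee\dots\vee Z_{n-3}=\mc M_P(K)$. Now $\pi$ is a product of $(n-4)/2$ sectors of dimension $d$. Hence
\[
[\mc M_P(K):\pi(\mc M(K))]=d\cdot d^{n-4}=d^{n-3}.
\]
By (E3), $\mc M(K)_\Theta$ has no other summand. So it is a factor.

The corresponding product of the $\wtd\varphi_i^\pm$ defines a second normal representation of this factor. We obtain an isomorphism
\[
Z_2\vee\dots\vee Z_{n-3}\simeq\wtd Z_2\vee\dots\vee\wtd Z_{n-3}.
\]
It sends $\pi(a)$ to $\wtd\pi(a)$. By Lem. \ref{fields}(c) and \eqref{link}, it sends $\varphi_i^\pm$ to $\wtd\varphi_i^\pm$. Both sides have infinite commutants, so the isomorphism is spatial by (F1). We identify the two Hilbert spaces accordingly. Then $Z_i=\wtd Z_i$ for $2\leq i\leq n-3$.

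Step 4. We identify the rest by Haag duality. Let $K_0=[t_3,t_{n-3})$. Merging the cells in $K_0'$ gives, in $\scr Z$ and $\wtd{\scr Z}$ respectively, the algebras
\[
Y=Z_2\vee Z_{n-3}\vee\mc M_P(K'),\qquad\wtd Y=Z_2\vee Z_{n-3}\vee\wtd Z_1\vee\wtd Z_{n-2}\vee\mc M_Q(\wtd K').
\]
By \eqref{pairs2}, we have $Z_3\vee\dots\vee Z_{n-4}=\mc M_Q(K_0)$ and $\wtd Y=\mc M_Q(K_0')=\mc M_Q(K_0)'$. Hence $Y\subset\wtd Y$. Conversely, $\wtd Z_1$, $\wtd Z_{n-2}$ and $\mc M_Q(\wtd K')$ commute with $Z_2\vee\dots\vee Z_{n-3}=\mc M_P(K)$. So they lie in $\mc M_P(K')$, and $Y=\wtd Y$.

Thus $\scr Z$ and $\wtd{\scr Z}$ are $6/n$-adjacent. For every $n$ we have joined $\mc M_P$ to $\mc M_Q$ by three $6/n$-adjacencies.
\end{proof}

\section{Nets of index one}

In this section, $\mc B$ is a split Haag dual net of index one on $\mc H$, and $\mc N=\mc B\otimes\ovl{\mc B}$.

\subsection{Cutting $\mc B\otimes\ovl{\mc B}$}

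\begin{lm}\label{inner}
Let $Y_1,\dots,Y_4$ be commuting infinite factors. Assume that $Y_2,Y_4$ are split and that
\[
(Y_1\vee Y_3)'=Y_2\vee Y_4,\qquad Y_4'=Y_1\vee Y_2\vee Y_3.
\]
Then every automorphism $\alpha$ of $Y_4'$ fixing $Y_1$ and $Y_3$ pointwise equals $\Ad v$ for a unitary $v\in Y_2$.
\end{lm}

\begin{proof}
The relative commutant of $Y_1\vee Y_3$ in $Y_4'$ is $Y_2$, so $\alpha(Y_2)=Y_2$. By (F1), $\alpha=\Ad u$ for some unitary $u$. It lies in $(Y_1\vee Y_3)'\simeq Y_2\otimes Y_4$. Choose a normal functional $f$ on $Y_4$ with $v_0=(\id\otimes f)(u)\neq0$. Then $v_0x=\alpha(x)v_0$ for all $x\in Y_2$. As $Y_2$ is a factor, $v_0$ is a multiple of a unitary $v$. Finally, $\alpha$ and $\Ad v$ agree on $Y_1$, $Y_2$ and $Y_3$.
\end{proof}

The hypotheses hold for the algebras of $\mc B$ on any partition into four consecutive arcs. They are preserved by tensor products.

\begin{pp}\label{cut}
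Let $L,C,R$ be consecutive arcs whose union $K$ is an arc. Then $\mc N(C)$ is generated by commuting admissible factors $Y^-,Y^+$ such that $\mc N(L)\vee Y^-$ and $Y^+\vee\mc N(R)$ are split.
\end{pp}

\begin{proof}
Step 1. Put $C_1=C$. Choose arcs $G_1,G_2$ with disjoint closures and an arc $C_2$, such that the closure of $K$ lies in the interior of $G_1$ and the closure of $C_2$ lies in the interior of $G_2$. The complement of $C_1\cup C_2$ consists of two arcs $A_-\supset L$ and $A_+\supset R$. We call the four arcs $G_i\cap A_\pm$ the collars, and list them in the order $(1,-),(1,+),(2,-),(2,+)$.

By (F3), write $\mc H=\mc H_-\otimes\mc H_+$ with $\mc B(A_\pm)$ acting on $\mc H_\pm$. Since the index is one, $\mc B(G_1)\vee\mc B(G_2)$ is the commutant of the algebras of the two complementary arcs. One of these lies in $A_-$ and the other in $A_+$. The same applies to $C_1,C_2$. Hence
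\[
X:=\mc B(G_1)\otimes\mc B(G_2)=X_-\otimes X_+,\qquad X^0:=\mc B(C_1)\otimes\mc B(C_2)=X_-^0\otimes X_+^0.
\]
Here $X_\pm^0\subset X_\pm$, and $X_\pm$ contains the algebras of the collars $(i,\pm)$.

Represent $X$ on its standard form $\mc K$, and let $j$ be conjugation by the modular conjugation. The two factorizations of $X$ give two factorizations into type I factors,
\[
B(\mc K)=F_1\otimes F_2=F_-\otimes F_+,\qquad F_i=\mc B(G_i)\vee j(\mc B(G_i)),\quad F_\pm=X_\pm\vee j(X_\pm).
\]
Let $Z=(X^0\vee j(X^0))'$, and write $Z_\bullet=Z\cap F_\bullet$. Then $Z=Z_1\otimes Z_2=Z_-\otimes Z_+$.

Step 2. We claim that
\begin{equation}\label{refine}
Z_1=(Z_1\cap F_-)\vee(Z_1\cap F_+).
\end{equation}
For $g\in S_3$, let $\lambda_g$ be the automorphism of $B(\mc K)^{\otimes3}$ that permutes the three copies of $F_-$ and fixes those of $F_+$. Let $\tau_g$ permute the copies of $F_2$ and fix those of $F_1$. These automorphisms preserve $X^{\otimes3}$ and $Z^{\otimes3}$, and they commute with $j^{\otimes3}$. They permute the three copies of each collar algebra. We record the four permutations as an element of $(S_3)^4$, the \textbf{symbol}. The symbol of $\lambda_g$ is $(g,1,g,1)$ and that of $\tau_g$ is $(1,1,g,g)$.

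Suppose that a word in these automorphisms has trivial symbol. Apply Lem. \ref{inner} to the tensor product of six copies of $\mc B$, three partitioned according to $C_1\subset G_1$ and three according to $C_2\subset G_2$. It shows that the word acts on $X^{\otimes3}$ as $\Ad v$ with $v\in(X^0)^{\otimes3}$. Since the word commutes with $j^{\otimes3}$, it equals $\Ad(v\,j^{\otimes3}(v))$. So it fixes $Z^{\otimes3}$ pointwise. Consequently, the action of any word on $Z^{\otimes3}$ depends only on its symbol.

Let $x\in Z_1$. Then $x\otimes1\otimes1$ is fixed by $\lambda_{(23)}$ and by all $\tau_h$. The commutator of $\tau_{(12)}$ and $\lambda_{(23)}$ has symbol $(1,1,c,1)$ with $c$ a $3$-cycle. So the symbols of words fixing $x\otimes1\otimes1$ include all $(1,1,a,b)$ where $a,b$ have the same sign. In particular, $\lambda_{(12)}\tau_h\lambda_{(12)}$ fixes $x\otimes1\otimes1$. Thus every $\tau_h$ fixes
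\[
y=\lambda_{(12)}(x\otimes1\otimes1)\in Z_+\otimes Z_-\otimes1.
\]
Since $y$ commutes with the third copy of $F_2$, it commutes with all three copies. Hence
\[
y\in(Z_+\cap F_1)\otimes(Z_-\cap F_1)\otimes1.
\]
For $a\in F_+$ and $b\in F_-$, the automorphism $\lambda_{(12)}$ sends $a\otimes b\otimes1$ to $ab\otimes1\otimes1$. Applying it to $y$ proves \eqref{refine}.

Step 3. We now work on the standard form $\mc K_1$ of $\mc B(G_1)$, so that $F_1=B(\mc K_1)$. By the split property and Haag duality, a type I factor lies between $\mc B(K)$ and $\mc B(G_1)$. So $a\otimes\ovl b\mapsto a\,j(b)$ is a faithful normal representation of $\mc N(K)$ on $\mc K_1$. In this representation,
\[
\mc N(C)'=Z_1,\qquad\mc N(L)\subset Z_1\cap F_-,\qquad\mc N(R)\subset Z_1\cap F_+.
\]
By \eqref{refine}, the algebras $Z_1\cap F_\pm$ are factors. They are split because they lie in $F_-$ and $F_+$. By (F3), $\mc K_1=\mc K_-\otimes\mc K_+$, where $Z_1\cap F_\pm$ acts on $\mc K_\pm$ with an infinite commutant $Y^\pm$. Then $\mc N(C)=Y^-\otimes Y^+$, so the $Y^\pm$ are injective. Moreover, $\mc N(L)\vee Y^-$ acts on $\mc K_-$ and $Y^+\vee\mc N(R)$ acts on $\mc K_+$.
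\end{proof}

\subsection{Invertibility}

\begin{thm}\label{invertible}
We have $\mc B\otimes\ovl{\mc B}\approx\one$.
\end{thm}

\begin{proof}
Let $C_i$ be the cells of $\scr D_k$, where $k\geq3$, numbered cyclically. Apply Prop. \ref{cut} to $C_i$ with $L=C_{i-2}\cup C_{i-1}$ and $R=C_{i+1}\cup C_{i+2}$. Assign the resulting factors $Y_i^-,Y_i^+$ to the two halves of $C_i$. This configuration has two coarsenings: $(\mc N(C_i))_i$, and $(T_i)_i$ where $T_i=Y_i^+\vee Y_{i+1}^-$.

Let $K=C_{i-1}\cup\dots\cup C_{i+2}$. The cuts in $C_i$ and $C_{i+1}$ give
\[
\mc N(K)\simeq\big(\mc N(C_{i-1})\vee Y_i^-\big)\otimes T_i\otimes\big(Y_{i+1}^+\vee\mc N(C_{i+2})\big).
\]
So there is a normal conditional expectation from $\mc N(K)$ onto $T_i$. By the split property, there is a type I factor $F$ with $T_i\subset\mc N(C_i\cup C_{i+1})\subset F\subset\mc N(K)$. The range of a normal conditional expectation on a type I factor is of type I \cite{Tom59}. Hence the $T_i$ are commuting factors of type $\mathrm I_\infty$ that generate all bounded operators. This configuration is unitarily equivalent to that of $\one$ on the same partition.
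\end{proof}

\section{Applications of Thm. \ref{comparison}}

\subsection{The anyons of a stacking factor}

\begin{pp}\label{invariance}
Let $\mc M,\mc N$ be completely rational nets. If $\mc M\approx\mc N\otimes\mc E$ for some net $\mc E$, then there is a fully faithful braided $*$-functor $\scr C(\mc N)\to\scr C(\mc M)$.
\end{pp}

\begin{proof}
Put $\mc X=\mc N\otimes\mc E$ and $\delta=1/64$. For $I=[a,b)$ write $I^\delta=[a-\delta,b+\delta)$. Each $\eps$-adjacency enlarges localization regions by at most $\eps$ on either side. So, for small $\eps$, a chain of adjacencies identifies the Hilbert spaces in such a way that
\[
\mc X(I)\subset\mc M(I^\delta),\qquad\mc M(I)\subset\mc X(I^\delta)
\]
whenever $I^\delta$ is an arc. Let
\[
K=[\tfrac18,\tfrac58),\qquad J_0=[\tfrac14,\tfrac12),\qquad J=[\tfrac14,\tfrac5{16}),\qquad\wtd J=[\tfrac7{16},\tfrac12).
\]

Step 1. Let $\rho\in\scr C(\mc N)$ be localized in $J_0$. Then $\rho\otimes\id$ is an endomorphism of $\mc X(K^{3\delta})$. Let $\widehat\rho$ be its restriction to $\mc M(K)$. The image lies in $\mc X(K^\delta)\subset\mc M(K^{2\delta})$. It commutes with the algebras of $\mc M$ on the two components of $K^{2\delta}\setminus K$, because $\rho\otimes\id$ fixes these pointwise. By Haag duality, $\widehat\rho$ is an endomorphism of $\mc M(K)$. If $\rho$ is localized in $I\subset J_0$, then $\widehat\rho$ is trivial on the arcs in $K\setminus I^\delta$.

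We have $\Hom(\rho,\sigma)\subset\mc X(J_0)\subset\mc M(K)$. Conversely, let $t\in\mc M(K)$ intertwine $\widehat\rho$ and $\widehat\sigma$. By Haag duality,
\[
t\in\mc M(J_0^\delta)\subset\mc X(J_0^{2\delta})\subset\mc M(K).
\]
So $t$ intertwines $\rho\otimes\id$ and $\sigma\otimes\id$ on $\mc X(J_0^{2\delta})$. As $\mc E(J_0^{2\delta})$ is a factor, $t\in\Hom(\rho,\sigma)\otimes1$. Thus $\rho\mapsto\widehat\rho$ is a fully faithful tensor $*$-functor.

Step 2. Let $\rho$ be simple and localized in $J$. We show that $\widehat\rho$ is the restriction of an object of $\scr C(\mc M)$, by an index count as in \cite{KLM01,Naa13}. Complete $I_1=J^\delta$ and $I_3=\wtd J^\delta$ to a partition $I_1,\dots,I_4$. Let $\lambda$ be the dual canonical endomorphism of
\[
\mc M(I_1)\otimes\mc M(I_3)\subset(\mc M(I_2)\vee\mc M(I_4))'.
\]
Its dimension is the index $\dim\scr C(\mc M)$.

Choose a dual $\rho^\vee$ localized in $\wtd J$ and a nonzero $r\in\Hom(\id,\rho\rho^\vee)$. By Haag duality and Step 1, $\widehat\rho$ and $\widehat{\rho^\vee}$ restrict to irreducible endomorphisms of $\mc M(I_1)$ and $\mc M(I_3)$. The operator $r$ commutes with $\mc M(I_2)$ and $\mc M(I_4)$, and it intertwines the identity with $\widehat\rho\otimes\widehat{\rho^\vee}$. By Frobenius reciprocity, $\widehat\rho\otimes\widehat{\rho^\vee}$ is contained in $\lambda$.

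For the same reason, $\lambda$ contains $x\otimes x^\vee$ for each simple $x\in\scr C(\mc M)$, with $x$ localized in $I_1$ and $x^\vee$ in $I_3$. These summands are irreducible and inequivalent, and their dimensions add up to $d(\lambda)$. So $\widehat\rho$ agrees with some $x$ on $\mc M(I_1)$, up to a unitary of $\mc M(I_1)$. By additivity, the same holds on $\mc M(K)$.

Step 3. By taking direct sums, we get a fully faithful tensor $*$-functor into $\scr C(\mc M)$ from the objects of $\scr C(\mc N)$ localized in $J$. These objects form a subcategory equivalent to $\scr C(\mc N)$. A unitary that transports $\rho$ from $J$ to $\wtd J$ also transports $\widehat\rho$ from $I_1$ to $I_3$. So the functor is braided by \eqref{braid}.
\end{proof}

\subsection{The main theorem}

\begin{pp}\label{factor}
Let $\mc M$ be Haag dual and $\mc N$ completely rational. Let $\fk F:\scr C(\mc N)\to\Rep(\mc M)$ be a fully faithful braided $*$-functor. Then $\mc M\approx\mc N\otimes\mc G$ for a Haag dual net $\mc G$. If $\mc M$ is completely rational and $\fk F$ is an equivalence onto $\scr C(\mc M)$, then $\mc G$ can be chosen split and of index one.
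\end{pp}

\begin{proof}
Let $x$ run through the simple objects of $\scr C(\mc N)$, and let $\ovl x$ be the complex conjugate sector of $\ovl{\mc N}$. Put $D=\dim\scr C(\mc N)$. The Longo--Rehren construction \cite[Prop. 4.10]{LR95} makes
\[
L=\bigoplus_x\fk F(x)\otimes\ovl x\in\Rep(\mc M\otimes\ovl{\mc N}),\qquad L_0=\bigoplus_x\ovl x\otimes x\in\Rep(\ovl{\mc N}\otimes\mc N)
\]
into haploid commutative $C^*$-Frobenius algebras of dimension $D$. Let
\[
\mc E=(\mc M\otimes\ovl{\mc N})_L,\qquad\mc B=(\ovl{\mc N}\otimes\mc N)_{L_0}.
\]
By Prop. \ref{ext}, both nets are Haag dual, and $\mc B$ is split of index $D^2/D^2=1$.

Consider the algebras $P=L\otimes\id$ and $Q=\id\otimes L_0$ for the net $\mc M\otimes\ovl{\mc N}\otimes\mc N$. Their extensions are $\mc E\otimes\mc N$ and $\mc M\otimes\mc B$. For a nontrivial simple $y$, modularity gives
\[
S(P,\id\otimes\ovl y\otimes y)=d(y)\sum_xd(x)\,\ovl{S(x,y)}=0.
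\]
In the same way, $S(\fk F(y)\otimes\ovl y\otimes\id,Q)=0$. So $P$ and $Q$ are transversal, and Thm. \ref{comparison} gives $\mc E\otimes\mc N\approx\mc M\otimes\mc B$. By Thm. \ref{invertible},
\[
\mc M\approx\mc M\otimes\mc B\otimes\ovl{\mc B}\approx\mc N\otimes\mc E\otimes\ovl{\mc B}.
\]
Take $\mc G=\mc E\otimes\ovl{\mc B}$. Under the additional hypotheses, Prop. \ref{ext} shows that $\mc E$ is also split of index one. Hence so is $\mc G$.
\end{proof}

\begin{thm}[Main theorem]\label{main}
Let $\omega_1,\omega_2$ be completely rational states.
\begin{enumerate}[label=(\arabic*)]
\item $\omega_1\sim\omega_2\otimes\eta$ for some invertible $\eta$ if and only if $\scr C(\omega_1)\simeq\scr C(\omega_2)$ as braided $C^*$-tensor categories.
\item $\omega_1\sim\omega_2\otimes\eta$ for some pure $\eta$ if and only if there is a fully faithful braided $*$-functor $\scr C(\omega_2)\to\scr C(\omega_1)$.
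\item $\omega_1$ is invertible if and only if $\scr C(\omega_1)$ is trivial.
\end{enumerate}
In (1) and (2), $\eta$ can be taken to be a state of qubits on $\Zbb^2$.
\end{thm}

\begin{proof}
We pass between states and nets by Prop. \ref{dictionary}.

(2): ``Only if'' is Prop. \ref{invariance}. For ``if'', take $\mc G$ as in Prop. \ref{factor} and realize it by a state $\eta$ as in Prop. \ref{realize}.

(1): If the categories are equivalent, we can take $\mc G$ split and of index one. By Thm. \ref{invertible}, $\eta$ is then invertible, with the complex conjugate state as an inverse. Conversely, let $\omega_1\sim\omega_2\otimes\eta$, and let $\eta_1$ be an inverse of $\eta$. Then $\omega_2\sim\omega_1\otimes\eta_1$. By (2), each of the two fusion categories embeds fully in the other. So they have the same number of simple objects, and the embeddings are equivalences.

(3): Apply (1) with a product state as $\omega_2$.
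\end{proof}

\subsection{Chiral examples}

\begin{eg}\label{example}
Let $\mc A$ be a completely rational conformal net. Then there is a completely rational state $\eta$ of qubits on $\Zbb^2$ with $\scr C(\eta)\simeq\Rep(\mc A)$. Every completely rational state with these anyons is in the phase of $\eta$ stacked with an invertible state.
\end{eg}

\begin{proof}
Set $\mc E([a,b))=\mc A((a,b))$. By \cite{KLM01}, this is a completely rational net in the sense of Def. \ref{rational}, with $\scr C(\mc E)=\Rep(\mc A)$. Let $\pi,\eta,U_k,e_W$ be as in Prop. \ref{realize}. Haag duality, the split property and the index each involve finitely many arcs at a time. So they pass from $\mc E$ to the net $I\mapsto\pi(\fk A_I)''$.

Let $\rho$ be a sector of $\mc E$ localized in $[\frac18,\frac38)$. Put $V_3=1$ and $V_{k+1}=V_k\prod_{W\in\scr D_k}\rho_W(e_W)$. For an arc $I$ of level $k$, define
\[
\wtd\rho_I(U_kaU_k^*)=V_k\,\rho_I(a)\,V_k^*\qquad(a\in\mc E(I)).
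\]
This does not depend on $k$, because $e_W$ either belongs to $\mc E(I)$ or is localized in $I'$. So $\wtd\rho$ is a sector of the lattice net, and it agrees with $\rho$ on arcs of level $3$. For sectors localized in $[\frac18,\frac14)$, intertwiners, tensor products and the braiding \eqref{braid} are all computed on arcs of level $3$. Hence $\rho\mapsto\wtd\rho$ is a fully faithful braided $*$-functor. So $\eta$ is completely rational with the stated anyons. The last claim is Thm. \ref{main}(1).
\end{proof}

\end{document}
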